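\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algr}{Algorithm}
\newtheorem*{remark*}{Remark}

\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\given}{\,|\,}
\newcommand{\Ex}{\mathbb{E}}

\begin{document}

\title{A Power Saving for Parametric Minimum Spanning Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When the edge weights of a graph with $n$ vertices and $m$ edges vary linearly with time, its minimum spanning tree changes $O(mn^{1/3})$ times. This bound, due to Dey, holds for all matroids and is tight for some of them. Whether it is tight for graphs has been open since 1998. We prove that it is not: the number of changes is $O(mn^{1/3-\varepsilon})$ for an absolute constant $\varepsilon>0$. Viewing the changes as switches in a graph filtration, we show that
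(i)~however time is cut into $W$ windows, an average edge enters or leaves the tree in only $O(W^{1-\kappa}\log m)$ of them, for a constant $\kappa>0$;
(ii)~a similar bound holds for any $n$ edges with consecutive slopes;
(iii)~an instance close to Dey's bound would have windows that violate~(ii).
The proof does not give a numerical value for $\varepsilon$.
\end{abstract}

\section{Introduction}

Counting the minimum spanning trees of a graph whose edge weights are linear functions of a parameter is a basic problem in parametric optimization. For $n$ vertices and $m$ edges, Gusfield~\cite{Gus} proved that there are $O(m\sqrt n)$ breakpoints, and Dey~\cite{Dey} lowered this to $O(mn^{1/3})$. Dey's proof applies to any matroid with $m$ elements and rank $n$, and Eppstein~\cite{E98} gave matroids that attain the bound. For graphs, Eppstein proved the lower bounds $\Omega(m\,\alpha(n))$~\cite{E98} and $\Omega(m\log n)$~\cite{E21}, and pointed to the gap that remains. To our knowledge, the upper bound has not been improved since 1998. A recent preprint~\cite{OAI} gives a power saving over Dey's bound for halving lines. That problem corresponds to uniform matroids, and we do not use the result.

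Our starting point is the treatment of graph persistence by Dey, Hou, and Parsa~\cite{DHP}. They describe the effect of a \emph{switch} of two consecutive edges in a filtration~\cite{CEM} through the minimum spanning forest. For a filtration with both additions and deletions, they separate the two kinds of operations and keep spanning forests only at a few checkpoints. This idea suits the parametric problem: relative to a threshold that moves with a fixed slope, edges of smaller slope are only added and edges of larger slope are only deleted. We use it to replace all edges outside a range of slopes by their forests at checkpoints. Our results are as follows:
\begin{enumerate}
\item Take at most $n$ edges with consecutive slopes and any $W$ disjoint time windows. Only $O(nW^{1-\kappa/2}\log n)$ pairs of an edge and a window are such that the edge enters or leaves the tree during the window. This is the only step that needs a graph rather than a matroid. See Section~\ref{sec:active}.
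\item If these edges exchange with one another $n^{4/3-o(1)}$ times, then the exchanges of a typical edge are spread almost evenly over an interval of time. See Sections~\ref{sec:extremal} and~\ref{sec:spread}.
\item Consequently, the parametric minimum spanning tree has $O(mn^{1/3-\varepsilon})$ breakpoints for an absolute $\varepsilon>0$. The same bound holds for parametric bottleneck paths. See Section~\ref{sec:main}.
\end{enumerate}

Several other ideas are borrowed. Contracting and deleting the edges whose status is fixed in a window goes back at least to~\cite{E94}. We combine it with Bor\r{u}vka steps and with a doubling argument in the spirit of gossip without duplicate transmissions~\cite{Ser}. Concave chains and their dual crossings come from~\cite{Dey,E98}. Katz and Silier~\cite{KS} study near-extremal incidence configurations through cell decompositions, and passing from incidences to sumsets by a projective map is due to Bourgain, Katz, and Tao~\cite{BKT}. Section~\ref{sec:spread} adapts the proof by Guth, Katz, and Zahl~\cite{GKZ} of Bourgain's discretized sum-product theorem~\cite{Bou}. We cannot simply quote that theorem, because the ratios of lengths in our instances are not bounded in terms of~$n$.

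\section{Preliminaries}

\paragraph{Parametric filtrations and swaps.}
Let $G$ be a connected graph, possibly with parallel edges. The weight of each edge is a linear function of the \emph{time} $t$, and we identify the edge with the corresponding line in the plane. A \emph{breakpoint} is a breakpoint of the weight of the minimum spanning tree as a function of $t$. A small perturbation does not reduce their number, so we assume that the slopes are distinct and that no two pairs of lines cross at the same time. Time ranges over a compact interval with all crossing times in its interior.

Adding the vertices and then the edges by increasing weight gives a graph filtration. Its negative edges form the minimum spanning forest $T_t=T_t(G)$. Each crossing of two lines is a switch. The forest changes exactly when one of the two edges is outside the forest and the other is the bottleneck of the forest path between its ends~\cite[Section~3]{DHP}. The two edges are then exchanged. We call this a \emph{swap} and identify it with the crossing point. Its entering line $\ell^+$ has smaller slope than its leaving line $\ell^-$.

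A \emph{window} is a half-open time interval. An edge is \emph{active} in a window if it takes part in a swap there. When counting active edges, we may move the ends of the windows slightly so that none is a crossing time. A \emph{slope class} is a set $A$ of at most $n$ edges that are consecutive in the order of slopes. We write $S$ for the set of swaps with both lines in $A$.

\paragraph{Chains and duality.}
Following a tree edge through time, and passing from $\ell^-$ to $\ell^+$ at every swap, gives a concave function $c$, called a \emph{chain}. There are $n-1$ chains, and at most two pass through any point. The dual of the line $w=\sigma t+\beta$ is the point $(\sigma,\beta)$, and the dual of the point $(t,w)$ is the line $\beta=w-\sigma t$. We mark duals by a star. The \emph{dual edge} of a swap is the segment between the duals of its two lines. The dual edges of a chain lie on the graph of the convex function $c^*(\sigma)=\max_t\,(c(t)-\sigma t)$, which we call its \emph{dual curve}. The next proposition is Dey's argument in the form we need.

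\begin{proposition}\label{prop:dey}
{\rm(i)} If $c_1^*-c_2^*$ changes sign $k$ times on an open interval $\Sigma$, then the chains $c_1,c_2$ meet in at least $k-2$ points, each a crossing of two lines with slopes in $\Sigma$.

{\rm(ii)} If $N$ swaps have at most $k_1$ leaving lines and at most $k_2$ entering lines, and $N\ge12\max(k_1,k_2)$, then their dual edges have at least $N^3/(288k_1k_2)$ crossings.
\end{proposition}
\begin{proof}
(i) Between the sign changes, choose $k-1$ local extrema with alternating signs. At such an extremum $\sigma$, the subdifferentials of $c_1^*$ and $c_2^*$ intersect. So there is a time $t$ at which both chains have a supporting line of slope $\sigma$, and $c_1(t)-c_2(t)=c_1^*(\sigma)-c_2^*(\sigma)$. These times are monotone in $\sigma$. Between two consecutive ones the chains cross, and their slopes lie in $\Sigma$.

(ii) Sample the leaving lines with probability $p_1=12k_2/N$ and, independently, the entering lines with probability $p_2=12k_1/N$. If there are $X$ crossings, Euler's formula for the surviving graph gives $p_1^2p_2^2X\ge p_1p_2N-3(p_1k_1+p_2k_2)=p_1p_2N/2$.
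\end{proof}

Thus the dual curves have $O(n^2)$ sign changes in total over the slope range of $A$, and $|S|=O(n^{4/3})$.

\paragraph{Dimension.}
To ignore factors $n^{o(1)}$ in a sequence of instances, we use Hrushovski's coarse dimension~\cite{Hru}; see~\cite[Section~2]{BB} for an exposition. Take a nonprincipal ultraproduct of copies of $(V_{\omega+\omega},\in)$, each equipped with a well-order and with constants naming one instance. The language is countable, and cardinalities, geometric constructions, and canonical choices are all definable.

Put $\rho=n^{1/3}$. For a set $Y$ that is finite in the sense of the ultraproduct, $\dim Y$ is the standard part of $\log_\rho|Y|$. We say that $Y$ has \emph{few} elements if $\dim Y\le0$. For an object $a$ and a finite list of parameters $\Pi$, let
\[\delta(a\given\Pi)=\inf\{\dim Y: a\in Y,\ Y\text{ is definable from }\Pi\}.\]
All our objects have finite dimension. We say that $a$ is \emph{independent} of $b$ over $\Pi$, written $a\perp b$, if $\delta(a\given\Pi,b)=\delta(a\given\Pi)$. A \emph{copy} of $a$ over $\Pi$ is an object that satisfies the same formulas with parameters $\Pi$. We use the following standard facts:
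\begin{itemize}
\item $\delta(a,b\given\Pi)=\delta(a\given\Pi)+\delta(b\given\Pi,a)$, and adding parameters never increases $\delta$. So $\delta$ obeys the rules of conditional entropy. Independence is symmetric, and parameters of dimension $0$ change no dimension.
\item Every nonempty $\Pi$-definable set $Y$ has an element $a$ with $\delta(a\given\Pi)=\dim Y$.
\item Given $a,b,\Pi$, there is a copy of $a$ over $\Pi$ that is independent of $b$ over $\Pi$.
\item (Saturation.) Countably many definable conditions have a common solution if every finite subfamily has one. In particular, a copy of $a$ extends to a copy of $(a,b)$.
\end{itemize}
Exponents such as $u,v,\gamma,\eta$ are ordinary positive rationals.

\paragraph{Cuttings and sumsets.}
Given $k$ lines, a number $2\le r\le k$, and a bounded region, there is an \emph{$r$-cutting}. This is a cover of the region by $O(r^2)$ triangles with disjoint interiors, such that each interior meets $O((k/r)\log k)$ of the given lines, and \emph{every} line meets $O(r)$ interiors. It is obtained by triangulating the arrangement of a random sample, and the last property is the zone theorem~\cite[Sections~4.6 and~6.4]{Mat}.

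We also use three results on finite sets of integers~\cite[Chapters~2 and~6]{TV}.
\begin{itemize}
\item (Balog--Szemer\'edi--Gowers.) Suppose $|Y_1|,|Y_2|,|Y_3|\le N$ and at least $N^2/K$ pairs in $Y_1\times Y_2$ have their sum in $Y_3$. Then some $Y\subseteq Y_1$ has $|Y|\ge N/(2K)^{O(1)}$ and $|Y-Y|\le(2K)^{O(1)}N$.
\item (Pl\"unnecke--Ruzsa.) If $|Y-Y|\le K|Y|$, then the iterated sumsets satisfy $|jY-kY|\le K^{j+k}|Y|$.
\item (Ruzsa covering.) If $|Y+Z|\le K|Y|$, then $K$ translates of $Y-Y$ cover $Z$.
\end{itemize}

\section{Counting active edges}\label{sec:active}

\subsection{Certifying edges in a random window}

Consider any graph with $M\ge2$ edges, not necessarily connected, and $W$ disjoint windows. Let $C=2^{34}$. After enlarging and subdividing windows, we may assume that they partition an interval and that $W=C^{2i}$. To \emph{shrink} the current interval, divide its windows into $C$ equal consecutive groups and keep one at random. After $2i$ shrinks, a uniformly random window remains.

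Write $e\prec f$ if $e$ is lighter than $f$ throughout the current interval. Two lines cross only once. Hence, if $\mu$ edges are fixed before a shrink and $U$ of their pairs are incomparable after it, then
\begin{equation}\label{eq:shrink}
\Ex\sqrt{2U}\le\mu/\sqrt C .
\end{equation}

\begin{algr}[Contracting edges]\label{alg}
The algorithm maintains weighted \emph{clusters}, which are the components of the edges contracted so far. Initially each vertex is a cluster of weight $1$. A cluster that no edge leaves is discarded. One round does the following:
\begin{enumerate}
\item Shrink the current interval.
\item For each cluster whose leaving edges have a unique $\prec$-minimal element, contract that edge. The weights of merged clusters are added.
\item Halve the weight of each cluster and then add $1$ to it.
\end{enumerate}
\end{algr}

An uncontracted edge $e$ is \emph{dead} if its ends are joined by a path of contracted edges and edges $f\prec e$, and \emph{live} otherwise. Throughout the current interval, contracted edges are in the forest and dead edges are not. So only live edges can be active. Notice that a $\prec$-minimal edge leaving a cluster is live.

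For a live edge $e$ at a cluster $X$, the \emph{reach} of $(e,X)$ is the total weight of the clusters reachable from $X$ by edges $f\prec e$, including $X$. Let $N_j$ count the pairs $(e,X)$ with reach at most $2^j$. Let $k$ be the number of clusters, $\Omega$ their total weight, and $\Phi=\sum_{j\ge0}4^{-j}N_j$.

\begin{proposition}\label{prop:rounds}
After $i$ rounds of Algorithm~\ref{alg}, $\Ex k=O((3/4)^iM)$.
\end{proposition}
\begin{proof}
Condition on the state before a round, and mark values after the round by primes.

Fix $X$ and $j$. Let $F$ be the set of live edges at $X$ with reach at most $2^j$, and let $F_1\subseteq F$ be the corresponding set after Step~1. Partition both sets according to the cluster at the other end. Live edges in one class are pairwise incomparable. By~\eqref{eq:shrink}, a class of size $\mu$ therefore keeps, in expectation, at most $\mu/\sqrt C$ edges beyond its first one. Now choose one edge from each nonempty class of $F_1$, say $\nu$ edges in all. Each is preceded under $\prec$ by fewer than $2^j$ of the others, since clusters have weight at least $1$. If $U$ pairs of $F$ are incomparable after Step~1, then $\binom\nu2\le U+\nu(2^j-1)$, so $\nu\le2^{j+1}+\sqrt{2U}$. It follows that
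\[\Ex|F_1|\le2^{j+1}+2|F|/\sqrt C.\]
Steps~2 and~3 create no live edge and reduce a reach by a factor of at most $2$. Hence $\Ex N_j'\le2^{j+2}k+2N_{j+1}/\sqrt C$.

At most $\Omega/32$ clusters have weight above $32$. The minimal edges at the other clusters are all counted by $N_5\le4^5\Phi$. By~\eqref{eq:shrink}, a cluster with $\mu$ minimal edges still has more than one after Step~1 with probability at most $\mu/\sqrt C$. Every cluster with just one takes part in a merge. Altogether,
\[\Ex k'\le\frac k2+\frac\Omega{32}+\frac{4^5\Phi}{\sqrt C},\qquad
\Omega'\le\frac\Omega2+k,\qquad
\Ex\Phi'\le8k+\frac{8\Phi}{\sqrt C}.\]
So the expectation of $k+\Omega/8+\Phi/64$ is multiplied by at most $3/4$ in each round. Its initial value is $O(M)$.
\end{proof}

\begin{proposition}\label{prop:active}
There is a constant $0<\kappa<1$ such that, for $M\ge2$ edges and $W$ disjoint windows, there are $O(MW^{1-\kappa}\log M)$ pairs of an edge and a window in which it is active.
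\end{proposition}
\begin{proof}
Run $i$ rounds and put $d=\lceil(4/3)^i\rceil$. At each cluster, split the ends of the live edges into as few \emph{groups} of size at most $d$ as possible. The number $\nu$ of groups satisfies $\nu\le2M$ and $\Ex\nu\le\Ex k+2M/d=O(M/d)$. At most $Md$ pairs of edges share a group. Shrink $i$ more times, and set aside the edges of all such pairs that are still incomparable. The expected number of edges set aside is $O(Md/C^i)=O(M/d)$.

Process the remaining live edges by increasing weight at one fixed time in the final window. Each group $Y$ holds a set $K(Y)$ of groups, initially $\{Y\}$. When an edge $e$ between groups $Y$ and $Y'$ is processed, both sets are replaced by their union. Edges processed at a common group are comparable. By induction, just before $e$ is processed, every member of $K(Y)$ is therefore joined to $Y$ by contracted edges and edges $f\prec e$, and likewise for $Y'$. As $e$ is live, the two sets are disjoint. So the step multiplies $\prod_Y|K(Y)|$ by at least $4$. This product never exceeds $\nu^\nu$, so at most $\nu\log_2\nu$ edges are processed.

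Thus a random window has $O((M/d)\log M)$ active edges in expectation. We can take $\kappa=\log(4/3)/(2\log C)$.
\end{proof}

\subsection{Restricting to a slope class}

Split the edges into $E_1$ and $E_2$ so that all slopes in $E_1$ are smaller than those in $E_2$. To \emph{freeze} $E_2$ at a checkpoint $\tau$, contract $T_\tau\cap E_2$ and delete the rest of $E_2$. Call the resulting graph $G_\tau$. The times below are not crossing times.

\begin{proposition}\label{prop:freeze}
We have $T_t\cap E_1\subseteq T_t(G_\tau)$ for $t\le\tau$, and $T_t\cap E_1\supseteq T_t(G_\tau)$ for $t\ge\tau$.
\end{proposition}
\begin{proof}
Subtract a common linear function so that the weights in $E_1$ fall and those in $E_2$ rise. Let $Z=T_\tau\cap E_2$, and let $e\in E_1$ have weight $w$ at time $t$.

Suppose that $t\le\tau$ and $e\notin T_t(G_\tau)$. Some cycle of $G$ through $e$ consists of edges of $Z$ and edges of $E_1$ of weight at most $w$ at time $t$. The latter edges also have weight at most $w$ at time $\tau$, and so do all edges on their paths in $T_\tau$. Replacing them by these paths gives a closed walk in the forest $T_\tau$. Hence each edge of $Z$ on the cycle lies on one of the paths. It has weight at most $w$ at time $\tau$, and so also at time $t$. Thus $e$ is the heaviest edge of the cycle, and $e\notin T_t$.

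Suppose that $t\ge\tau$ and $e\notin T_t$. The ends of $e$ are joined by a path of edges lighter than $w$ at time $t$. Its edges in $E_2$ were lighter than $w$ at time $\tau$. Replace them by their paths in $T_\tau$. Every new edge is in $Z$, or is in $E_1$ and still lighter than $w$ at time $t$. Hence $e\notin T_t(G_\tau)$.
\end{proof}

Reversing time gives the symmetric statement for freezing $E_1$. We can now prove the result of this section.

\begin{theorem}\label{thm:active}
For a slope class $A$ and $W$ disjoint windows, there are $O(nW^{1-\kappa/2}\log n)$ pairs of an edge of $A$ and a window in which it is active.
\end{theorem}
\begin{proof}
Let $E_{\rm hi}$ and $E_{\rm lo}$ be the edges with slopes above and below those of $A$. Assume that the windows partition an interval, and group them into $O(\sqrt W)$ blocks of $O(\sqrt W)$ consecutive windows. For a block from $t_1$ to $t_2$, let $y$ be the decrease of $|T_t\cap E_{\rm hi}|$ and let $z$ be the increase of $|T_t\cap E_{\rm lo}|$. The sum of $y+z$ over all blocks is at most $2n$.

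Obtain $G^+$ by freezing $E_{\rm hi}$ at $t_2$ and then, in the resulting graph, $E_{\rm lo}$ at $t_1$. Obtain $G^-$ in the same way with $t_1$ and $t_2$ exchanged. Both graphs have edge set $A$. By Proposition~\ref{prop:freeze}, throughout the block,
\[T_t(G^-)\subseteq T_t\cap A\subseteq T_t(G^+).\]
After the first freezing for $G^+$, the forest at $t_1$ is $T_{t_1}\setminus E_{\rm hi}$ with $y$ edges added. After the first freezing for $G^-$, the forest at $t_2$ is $T_{t_2}\setminus E_{\rm hi}$ with $y$ edges removed. Therefore
\[|T_t(G^+)|\le|T_{t_1}\cap A|+y,\qquad |T_t(G^-)|\ge|T_{t_2}\cap A|-y=|T_{t_1}\cap A|-z.\]
Suppose an edge of $A$ is active in a window for $G$ but for neither of $G^\pm$. Then it lies in $T_t(G^+)\setminus T_t(G^-)$ throughout the window, so each window has at most $y+z$ such edges. They contribute $O(n\sqrt W)$ pairs in total. Proposition~\ref{prop:active}, applied to $G^+$ and $G^-$ in each block, bounds the other pairs.
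\end{proof}

\section{Analyzing near-extremal slope classes}\label{sec:extremal}

From now on, suppose that no bound $|S|=O(n^{4/3-\varepsilon})$ holds for slope classes. Then there is a sequence of instances with $n\to\infty$ whose ultraproduct has $\dim S=4$. Call $s\in S$ \emph{typical} if $\delta(s)=4$. Both lines of a typical swap have dimension $3$. Indeed, by Proposition~\ref{prop:dey}, the swaps with a line in a set of dimension less than $3$ form a set of dimension less than $4$.

We first cut the chains into short pieces that behave like points. We then look at one piece from several points on a common line, which gives sets with small sums.

\subsection{Cutting chains into pieces}\label{sec:pieces}

A \emph{piece} is a run of consecutive swaps of one chain. We also regard it as the arc of the chain from the first of these swaps to the last.

\begin{proposition}\label{prop:cells}
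Let $v\le1/4$. There are $O(\rho^{2v})$ \emph{cells} $D$, each with a set $A_D\subseteq A$ of $O(\rho^{3-2v})$ lines, and $O(\rho^{3+v})$ pieces that partition all but $O(\rho^{3+v})$ swaps of $S$. Each piece is assigned to a cell $D$ and uses only lines of $A_D$.
\end{proposition}
\begin{proof}
Let $r=\lceil\rho^v\rceil$ and $b=\lceil n/r\rceil$. At each abscissa in the slope range of $A$, rank the dual curves by height. The ranks have total variation $O(n^2)$ by Proposition~\ref{prop:dey}. Divide them into $O(r)$ bands of at most $b$ consecutive ranks. For a random offset of the bands, and hence for some offset, the curves change bands $O(n^2/b)=O(nr)$ times.

Say that a line \emph{belongs} to a band if a curve through its dual point is in that band just to the left or right of the point. If $d$ curves pass through the point, they occupy $d$ consecutive ranks, so the line belongs to at most $2+d/b$ bands. The sum of $d$ over $A$ is at most $|S|+n=O(\rho^4)$. Hence there are $O(n)$ memberships in all.

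Sort the lines of each band by slope and cut them into groups of $\lceil n/r^2\rceil$. These $O(r^2)$ groups are the cells. Assign a swap to a cell if its dual edge stays in the band and both its lines are in the group. A cut between two groups is crossed by at most $b$ curves of the band. So $O(nr+r^2b)=O(nr)$ swaps are unassigned. The pieces are the maximal runs assigned to one cell. A run ends only at an unassigned swap, at a change of band, or at the last swap of the chain in $S$. So there are $O(nr)$ pieces.
\end{proof}

A typical swap $s$ lies on a piece $c$ of some cell $D$, and we call $c$ typical too. For either line $\ell$ of $s$, we have $3\le\delta(D)+\delta(\ell\given D)\le2v+(3-2v)$. Hence $\delta(D)=2v$ and $\delta(D\given\ell)=0$. The pieces of $D$ form a set of dimension at most $3-v$, since only $O(\rho^{2v-\gamma})$ cells have more than $\rho^{3-v+\gamma}$ pieces.

\emph{For the rest of this section, all swaps and pieces belong to $D$, and $D$ is an implicit parameter.} By Proposition~\ref{prop:dey}(i), the dual edges of $k$ pieces have $O(k^2+|A_D|^2)$ crossings. Let $\Pi$ be parameters with $\delta(s\given\Pi)>3-2v$. Apply Proposition~\ref{prop:dey}(ii) to the swaps whose lines and piece lie in $\Pi$-definable sets of nearly minimal dimension containing $\ell^-,\ell^+,c$. This gives
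\begin{equation}\label{eq:dey}
3\,\delta(s\given\Pi)\le\delta(\ell^-\given\Pi)+\delta(\ell^+\given\Pi)+2\max\{\delta(c\given\Pi),\,3-2v\}.
\end{equation}
We know that $\delta(s)=4-2v$ and $\delta(\ell^\pm)=3-2v$. So $\delta(c)=3-v$, and~\eqref{eq:dey} is an equality for empty $\Pi$. The next proposition collects the consequences that we need.

\begin{proposition}\label{prop:basic}
Let $s$ be a typical swap on the piece $c$.
\begin{enumerate}
\item[\rm(i)] If $\Pi\perp s$, $\delta(Z\given\Pi,s)=0$, and $\delta(Z\given\Pi)\le v$, then
\[\delta(Z\given\Pi)\le\delta(Z\given\Pi,\ell^-)+\delta(Z\given\Pi,\ell^+)+2\,\delta(Z\given\Pi,c).\]
\item[\rm(ii)] If $\Pi\perp c$, then $c$ misses every line in a $\Pi$-definable family of dimension less than $v$.
\item[\rm(iii)] If $\Pi\perp s$, then the dual edge of $s$ misses every dual line in a $\Pi$-definable family of dimension less than $1-v$.
\end{enumerate}
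\end{proposition}
\begin{proof}
(i) For $y\in\{s,\ell^-,\ell^+,c\}$ we have $\delta(y\given\Pi,Z)=\delta(y)-\delta(Z\given\Pi)+\delta(Z\given\Pi,y)$. In particular $\delta(c\given\Pi,Z)\ge3-2v$ and $\delta(s\given\Pi,Z)>3-2v$. Substitute these values into~\eqref{eq:dey}.

(ii) Any line meets $O(|A_D|)$ pieces. So the pieces met by the family form a $\Pi$-definable set of dimension less than $3-v$.

(iii) By convexity, any dual line meets $O(1)$ dual edges of each piece. So the swaps concerned form a $\Pi$-definable set of dimension less than $4-2v$.
\end{proof}

For $u\le v/3$, fix a $\rho^u$-cutting for $A_D$ that covers the pieces. In the dual plane, fix a $\rho^u$-cutting for the duals of the first points of the pieces that covers the dual edges. By (ii) and (iii), $c$ lies in the interior of one primal triangle $P=P_u(c)$, and the dual edge of $s$ lies in the interior of one dual triangle $\Delta=\Delta_u(s)$. Either line of $s$ determines $\Delta$. We claim that
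\begin{equation}\label{eq:triangles}
\delta(P)=\delta(\Delta)=2u,\qquad\delta(P\given\ell^\pm)=\delta(\Delta\given c)=u,\qquad\delta(c\given\Delta)=\delta(c)-u.
\end{equation}
Both lines cross $P$, so $\delta(\ell^\pm\given P)\le\delta(\ell^\pm)-u$, that is, $\delta(P\given\ell^\pm)\le\delta(P)-u$. Next, move a point along $c$ from $s$ to the first point. By (ii), its dual line never passes through a vertex of $\Delta$, so it keeps crossing $\Delta$. Hence $\delta(c\given\Delta)\le\delta(c)-u$, that is, $\delta(\Delta\given c)\le\delta(\Delta)-u$. Both $\delta(P)$ and $\delta(\Delta)$ are at most $2u$, so (i) with $Z=P$ and with $Z=\Delta$ gives~\eqref{eq:triangles}.

\subsection{Linking two pieces}

\begin{definition}
Two pieces $c,c_0$ are \emph{linked} if $c\perp c_0$ and they contain typical swaps $s_1,s_0$, respectively, whose dual edges cross. We then put $\Delta_u(c,c_0)=\Delta_u(s_1)=\Delta_u(s_0)$.
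\end{definition}

\begin{proposition}\label{prop:linked}
Linked pieces exist. If $c,c_0$ are linked and $u\le v/3$, then every line meeting both has its dual point in the interior of $\Delta_u(c,c_0)$.
\end{proposition}
\begin{proof}
Remove finitely many definable sets of dimension less than $4-2v$ from the swaps of $D$. By Proposition~\ref{prop:dey}(ii), the crossings of the remaining dual edges have dimension at least $6-2v$. If they involve $k$ pairs of pieces, their number is at most $2k+|A_D|^2$ by Proposition~\ref{prop:dey}(i). So these pairs also have dimension $6-2v$. By saturation, there is a crossing whose two swaps are typical and whose pieces satisfy $\delta(c,c_0)=6-2v$. These pieces are linked.

Each line spanned by a side of a dual triangle corresponds to a pencil of concurrent or parallel primal lines. Add the pencil of vertical lines. By Proposition~\ref{prop:basic}(ii), both pieces miss one canonically chosen member of each pencil. Among the other members, those meeting $c$ form a closed interval, and so do those meeting $c_0$. The ends of the intervals for $c_0$ form a $c_0$-definable family of dimension at most $2u$, so $c$ misses them. The same holds with $c$ and $c_0$ exchanged. Hence the two intervals are disjoint in every pencil.

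Now start with the line through $s_1$ and $s_0$, whose dual is the crossing of their dual edges. Move the two points along their pieces. The joining line never belongs to one of the pencils, so its dual stays inside the triangle.
\end{proof}

The next proposition says that a line through $c$, together with the rough direction in which $c$ is seen from $c_0$, locates $c$.

\begin{proposition}\label{prop:locate}
Let $c,c_0$ be linked, let $q$ be a swap on $c_0$, and let $s$ be a typical swap on $c$ with $s\perp q$. Let $\ell$ be a line of $s$, and let $u'<u\le v/3$. Then $P=P_{u'}(c)$ is definable from $q$, $\ell$, and $\Delta=\Delta_u(c,c_0)$.
\end{proposition}
\begin{proof}
The line $q^*$ crosses $O(\rho^u)$ dual triangles. Each defines a \emph{wedge}, the union of the lines through $q$ whose duals are interior to the triangle. By Proposition~\ref{prop:linked}, $c$ lies in the wedge of $\Delta$. So $\delta(\Delta\given q,c)=0$ and $\delta(\Delta\given q)\le u$. By~\eqref{eq:triangles},
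\[\delta(c\given\Delta)\ge\delta(c\given q,\Delta)=\delta(c)-\delta(\Delta\given q)\ge\delta(c)-u=\delta(c\given\Delta).\]
Hence $\delta(\Delta\given q)=u$, and $c\perp q$ over $\Delta$. A line of $s_1$ determines $\Delta$, so $\delta(P\given q,\Delta)=\delta(P\given\Delta)\ge u'$. Thus
\begin{equation}\label{eq:wedge}
\delta(P,\Delta\given q)\ge u+u'>2u'.
\end{equation}

Consider the arrangement of the lines bounding the wedges and the lines spanned by the sides of the primal $\rho^{u'}$-cutting. Its vertices, which include $q$, form a $q$-definable set of dimension at most $4u<1-v$. Rotate $\ell^-$ about $s$ into $\ell^+$, following the dual edge. By Proposition~\ref{prop:basic}(iii), the line meets no vertex on the way. Therefore the closed wedge of $\Delta$ contains an end of the chord $\ell\cap P$ either for both choices of $\ell$ or for neither.

Suppose it does for both. A point other than $q$ lies in at most two closed wedges, so $\delta(P,\Delta\given q,\ell^\pm)=\delta(P\given q,\ell^\pm)=u'$. Proposition~\ref{prop:basic}(i) then gives $\delta(P,\Delta\given q)\le2u'$, contrary to~\eqref{eq:wedge}.

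So the wedge meets $\ell$ in a projective interval that contains $s$ and neither end of the chord. This interval is interior to $P$, and hence determines $P$.
\end{proof}

Fix linked pieces $c,c_0$, and let $p$ be the first point of $c$. Let $e$ be a copy of $s_0$ over $c_0$ that is independent of $c$ over $c_0$. Then $e$ is typical and $e\perp c$. Let $\ell_0$ be \emph{either} line of $e$. A \emph{direction} is a copy of $e$ over $(c,\ell_0)$. Every direction is a point of $\ell_0$, determines $\ell_0$, and lies on a piece linked to $c$. For a direction $f$, let $\Gamma_u(f)$ be the dual triangle containing the dual of the line through $p$ and $f$. Thus $\Gamma_u(e)=\Delta_u(c,c_0)$.

\begin{proposition}\label{prop:directions}
Let $u\le v/3$.
{\rm(i)} For every direction $f$, we have $\ell_0\perp(c,\Gamma_u(f))$.
{\rm(ii)} If the directions $f,f'$ are independent over $(c,\ell_0)$, then $\delta(\Gamma_u(f),\Gamma_u(f')\given f,f')=2u$.
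\end{proposition}
\begin{proof}
(i) It suffices to treat $f=e$. Apply Proposition~\ref{prop:locate} with the two pieces exchanged, $q=p$, and $s=e$. For all $u'<u$ it gives $\delta(\Gamma_u(e)\given c,\ell_0)\ge\delta(P_{u'}(c_0)\given c,\ell_0)=u'$. Since $\delta(\Gamma_u(e)\given c)=u$ and $c\perp\ell_0$, the claim follows.

(ii) Write $\Gamma=\Gamma_u(f)$ and $\Gamma'=\Gamma_u(f')$. The objects $c,f,f'$ are mutually independent over $\ell_0$. With (i), this gives $c\perp(f,f')$ and $f\perp(c,\Gamma')$. As $\delta(\Gamma'\given f')\le u$,
\[\delta(c\given\Gamma')\ge\delta(c\given f,f',\Gamma')=\delta(c)-\delta(\Gamma'\given f,f')\ge\delta(c)-u=\delta(c\given\Gamma').\]
So $\delta(\Gamma'\given f,f')=u$, and $c\perp(f,f')$ over $\Gamma'$.

Some typical swap $s$ on $c$ has $\Delta_u(s)=\Gamma'$. Passing to a copy, take $s\perp(f,f')$ over $(c,\Gamma')$. Then $s\perp f$, and $s\perp(f,f')$ over $\Gamma'$. A line $\ell$ of $s$ determines $\Gamma'$, so $s\perp(f,f')$ over $\ell$ as well. For every $u'<u$, Proposition~\ref{prop:locate} with $q=f$ now yields
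\[\delta(\Gamma\given f,f',\Gamma')\ge\delta(\Gamma\given f,f',\ell)\ge\delta(P_{u'}(c)\given f,f',\ell)=u'.\]
Since $\delta(\Gamma\given f)\le u$, this proves (ii).
\end{proof}

\subsection{Choosing coordinates}

We now set $v=1/4$ and $u=1/60$, so that $5u=v/3$. Put $e_4=e$, and choose directions $e_1,e_2,e_3$ so that $c,e_1,\ldots,e_4$ are mutually independent over $\ell_0$. The four directions are distinct because $\delta(e\given\ell_0)=1$.

Choose projective coordinates, definable from $e_1,e_2,e_3$, in which $\ell_0$ is the line at infinity and the lines through $e_i$ are the level sets of $\pi_i$, where
\[\pi_1(a,b)=a,\qquad\pi_2(a,b)=b,\qquad\pi_3(a,b)=a+b,\qquad\pi_4(a,b)=b+xa.\]
After exchanging $e_1$ and $e_2$ if necessary, $0<|x|\le1$. The number $x$ is the image of the time of $e$ under a M\"obius map $\psi$ definable from $e_1,e_2,e_3$. The point $p$ is not on $\ell_0$, by Proposition~\ref{prop:basic}(ii). From now on $(a,b)$ denotes its coordinates.

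\begin{proposition}\label{prop:scale}
There is a unit of length $\lambda$ with $\delta(\lambda\given e_1,e_2,e_3)=0$ for which the following hold over $\Pi_0=(D,e_1,e_2,e_3,\lambda)$, once both coordinates are divided by $\lambda$:
\begin{enumerate}
\item[\rm(C1)] The integers $\fl a$, $\fl b$, and $\fl a+\fl b$ lie in definable sets of dimension at most $u$. Moreover, $\delta(\fl a,\fl b)=2u$.
\item[\rm(C2)] We have $x\perp(a,b)$ and $\delta(\fl{b+xa}\given x)\le u$.
\end{enumerate}
\end{proposition}
\begin{proof}
Each dual triangle crossed by $e_i^*$, except the one containing $\ell_0^*$, defines a bounded open interval of values of $\pi_i$. This gives a family $\mathcal I_i$ of $O(\rho^u)$ disjoint intervals. The triangle $\Gamma_u(e_i)$ has positive dimension over $e_i$, so it is not the exception. Its interval $I_i$ contains $\pi_i(p)$. With $E=(e_1,\ldots,e_4)$, Proposition~\ref{prop:directions}(ii) gives
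\begin{equation}\label{eq:strips}
\delta(I_i\given E,I_j)=u\qquad(i\ne j).
\end{equation}

For distinct $i,j,k$, we claim that the $\pi_j$-image of the parallelogram $\pi_i^{-1}(I_i)\cap\pi_k^{-1}(I_k)$ meets few members of $\mathcal I_j$. On a line bounding the strip $\pi_k^{-1}(I_k)$, the members of $\mathcal I_i$ cut out disjoint segments. Their $\pi_j$-images have $O(\rho^u)$ intersections with members of $\mathcal I_j$ in total. So only $O(\rho^{u-\gamma})$ of the images meet more than $\rho^\gamma$ members, and by~\eqref{eq:strips} the one from $I_i$ is not among them. The same holds for all four sides, which proves the claim.

Let $I_i$ be the longest of the four intervals, and let $\lambda_0$ be its length. Take $\{j,k\}=\{1,2,3\}\setminus\{i\}$ if $i\le3$, and $\{j,k\}=\{1,2\}$ if $i=4$. When $\pi_j$ is written in terms of $\pi_i$ and $\pi_k$, the coefficient of $\pi_i$ has absolute value at least $1$. By the claim, some interval of length at least $\lambda_0$ meets $I_j$ and meets at most $K$ members of $\mathcal I_j$, where $\log_\rho K$ is infinitesimal. We take $K$ to be a power of two, so that $\delta(K)=0$.

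For $I\in\mathcal I_j$, let $\Lambda(I)$ be the supremum of the lengths of intervals that meet $I$ and at most $K$ members in all. Then $\lambda_0\le\Lambda(I_j)$. Also $\Lambda(I_j)<\infty$, because $I_j$ is not among the first or last $K$ members. Sort $\mathcal I_j$ by $\Lambda$, and consider the run from the first member with $\Lambda\ge\lambda_0$ up to $I_j$. Its start is definable from $(E,I_i)$, so by~\eqref{eq:strips} the run has dimension $u$. Its member whose position is divisible by the highest power of two therefore has dimension $0$ over $e_1,e_2,e_3$. Let $\lambda_j$ be the value of $\Lambda$ at this member. Define $\lambda_k$ in the same way, put $\lambda=\min(\lambda_j,\lambda_k)$, and rescale.

All four intervals now have length at most $1$. This gives the upper bounds in (C1) and (C2). The independence in (C2) holds by the choice of the directions. Since $\Lambda(I_j)\ge1$, some interval of length $1/2$ meets $I_j$ and at most $K$ members of $\mathcal I_j$. It contains a multiple of $1/4$ within distance $2$ of $\pi_j(p)$, and $I_j$ is within $K$ places of that number. So $\delta(I_j\given\Pi_0,\fl a,\fl b)=0$, and likewise for $I_k$. By~\eqref{eq:strips}, $\delta(\fl a,\fl b\given\Pi_0)=2u$.
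\end{proof}

\begin{proposition}\label{prop:nonconc}
The following also holds over $\Pi_0$:
\begin{enumerate}
\item[\rm(C3)] If $\Pi\perp(a,b,x)$ and $L\ge1$ is $\Pi$-definable, then $\delta(\fl{Lx}\given\Pi)+\delta(\fl{a/L}\given\Pi)\ge u$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\Gamma=\Gamma_{5u}(e)$. The list $(\Pi_0,\Pi)$ is independent of $(c,e)$ over $\ell_0$. By Proposition~\ref{prop:directions}(i), it is independent of $(c,\Gamma)$. So there is a typical swap $s$ on $c$ with $\Delta_{5u}(s)=\Gamma$ and $s\perp(\Pi_0,\Pi)$. We work over these parameters. Put
\[U=\fl{a/L},\qquad V=\fl{Lx},\qquad Y=\fl{b+x(a-LU)},\qquad Z=(U,V,Y).\]
Here $Y$ is the rounded height, at abscissa $LU$, of the line through $p$ and $e$. We may assume $\delta(V)\le u$. The numbers $\fl a,\fl b,V$ determine $Z$ up to $O(1)$ choices. Hence $\delta(Z)\le3u$ and $\delta(Z\given c)\le\delta(V)$. By (C1) and (C2),
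\[\delta(Z)\ge\delta(U)+\delta(V)+\delta(Y\given x,\fl a,U)=\delta(U)+\delta(V)+u.\]

Take a definable set of dimension less than $4u$ containing $Z$. To each of its triples attach four points: $(LU,Y)$, $(LU,Y+1)$, and the points of $\ell_0$ with parameters $V/L$ and $(V+1)/L$. The duals of all these points cross a set of triangles of the $\rho^{5u}$-cutting that has dimension less than $9u$. Since $\delta(\Gamma)=10u$, none of them crosses $\Gamma$. So all lines with duals inside $\Gamma$ have the same rounded parameter $V$ and the same rounded height $Y$ at $LU$. Thus $\Gamma$ and $U$ determine $Z$, which gives $\delta(Z\given s)=0$ and $\delta(Z\given\ell^\pm)\le\delta(U)$.

Proposition~\ref{prop:basic}(i) now reads $\delta(U)+\delta(V)+u\le2\delta(U)+2\delta(V)$.
\end{proof}

\section{Spreading swaps along a line}\label{sec:spread}

This section uses only (C1)--(C3), and $\Pi_0$ is implicit. Roughly, the first two conditions say that $a$ lies in an approximate group that is preserved by multiplication by $x$. We show that $x$ must then be spread over an entire interval. We add further parameters along the way. Each has dimension $0$ or is independent of $(a,b,x)$, so the three conditions remain true.

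\subsection{Finding an approximate group}

\begin{proposition}\label{prop:group}
After adding parameters of dimension $0$, there are definable sets of integers $Y_a\ni\fl a$ and $Y_b\ni\fl b$ such that $Y_a$, $Y_a-Y_a$, $Y_b$, and $Y_b-Y_b$ all have dimension $u$.
\end{proposition}
\begin{proof}
Let $Y_1,Y_2,Y_3$ be the sets in (C1), and let $N$ be the largest of their sizes. Call a pair in $Y_1\times Y_2$ good if its sum is in $Y_3$. Apply the Balog--Szemer\'edi--Gowers theorem, remove the resulting set from $Y_1$, and repeat while good pairs remain. This process is definable. Let $Y_a$ be the removed set that contains $\fl a$, and suppose that $N^2/K$ good pairs remained just before its removal.

These pairs have dimension $2u$. Otherwise, for some $\gamma$, the pair $(\fl a,\fl b)$ would lie in the definable set left when the number of good pairs first falls below $\rho^{2u-\gamma}$. So $\log_\rho K$ is infinitesimal, and $Y_a$ has the stated properties. Every earlier step removed at least $N/(2K)^{O(1)}$ elements, so the index of this step has dimension $0$. The same argument gives $Y_b$.
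\end{proof}

Put $H=Y_a-Y_a+[-1,1]$ and $H'=Y_b-Y_b+[-1,1]$. Write $Y\sqsubset H$ if few translates of $H$ cover $Y$. The Pl\"unnecke--Ruzsa inequality and Ruzsa covering give $H+H\sqsubset H$ and $H'+H'\sqsubset H'$. Call $y$ a \emph{multiplier} if the dilate $yH$ satisfies $yH\sqsubset H$. Sums and differences of multipliers are multipliers.

\begin{proposition}\label{prop:multiplier}
The number $x$ is a multiplier, and $H'\sqsubset H$. There is a positive $h\in Y_a-Y_a$ with $\delta(h)=u$, $h\perp(a,b,x)$, and $hx\in H'+[-3,3]$.
\end{proposition}
\begin{proof}
By (C1) and (C2), $\delta(\fl a\given x,\fl{b+xa})=u$. Let $(a',b')$ be a copy of $(a,b)$ over $(x,\fl{b+xa})$, independent of $(a,b)$ over these parameters. Put $h=|\fl{a'}-\fl a|$. Then $\delta(h\given a,b,x)=u\ge\delta(h)$. Also $|x(a'-a)-(b-b')|<1$, so $hx\in H'+[-3,3]$.

The set $F=\{d\in Y_a-Y_a:xd\in H'+[-3,3]\}$ is $x$-definable and contains $h$, so it has dimension $u$. By Ruzsa covering, few translates of $F-F$ cover $Y_a-Y_a$. Hence $xH\sqsubset H'$. The same argument with $\fl{a+b}$, and with $a$ and $b$ exchanged, gives $H'\sqsubset H$.
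\end{proof}

Add $h$ as a parameter. Also add the least power of two that bounds the number of translates of $H$ needed to cover $xH$. Then $x$ lies in a definable set $X\subseteq[-1,1]$ of finite dimension that consists of multipliers and satisfies $hX\sqsubset H$.

\subsection{Comparing scales}

Write $\dim_LY$ for the dimension of $\{\fl{y/L}:y\in Y\}$. For $L\ge1$, let $g(L)$ be the maximum of $\dim_1(H\cap J)$ over intervals $J$ of length $L$. The function $g$ is nondecreasing, with $g(1)=0$ and $g(2L)=g(L)$. We have
\begin{equation}\label{eq:cover}
\dim_1(Y\cap J)\le g(L)\quad\text{for }Y\sqsubset H\text{ and }|J|=L,\qquad\quad\dim_LH=u-g(L).
\end{equation}
The first statement and the lower bound in the second are immediate. For the upper bound, add a $3L$-separated subset of $H$ to the best set $H\cap J$, and use $\dim_1(H+H)=u$.

Since $\delta(h)=u$, the number $h$ is not among the $\rho^{u-\gamma}$ smallest positive elements of $Y_a-Y_a$, for any $\gamma$. So $g(h)=u$, and few intervals of length $h$ cover $H$. Condition (C3) with $L=h$ now gives $\delta(\fl{hx})=u$.

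Let $L\in[1,h]$ be $\Pi$-definable, and let $x'$ be a copy of $x$ with $x'\perp\Pi$. Then
\begin{equation}\label{eq:scales}
g(L)\le\delta(\fl{Lx'}\given\Pi)\le u-g(h/L),\qquad\quad\delta(\fl{hx'/L}\given\Pi)\ge u-g(L).
\end{equation}
For the first inequality, extend $x'$ to a copy of $(a,b,x)$ independent of $\Pi$, and use (C3) and~\eqref{eq:cover}. The other two follow from~\eqref{eq:cover}, $hX\sqsubset H$, and $\delta(\fl{hx'})=u$. In particular, $g(L)+g(h/L)\le u$.

\begin{proposition}\label{prop:cutoff}
For $\gamma<u/4$, there is a definable $\varphi\in(0,1)$ with $g(1/\varphi)>0$ and $g(1/\varphi^2)\le4\gamma$.
\end{proposition}
\begin{proof}
The count that defines $g(L)$ at most doubles when $L$ doubles. So there are definable powers of two $L_1,L_2$ with $g(L_1)=u-2\gamma$ and $g(L_2)=u-\gamma$. By~\eqref{eq:cover}, $\dim_{L_1}(hX)\ge2\gamma$ and $\dim_{L_2}(hX)\le\gamma$. Hence two elements of $X$ have a difference $\varphi$ with $L_1\le\varphi h\le L_2$. This $\varphi$ is a multiplier, $\varphi<1$, and $g(1/\varphi)\le u-g(\varphi h)\le2\gamma$.

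Let $L\ge1$ and $|J|=L/\varphi$. Then $\dim_1(\varphi(H\cap J))\le g(L)$ by~\eqref{eq:cover}, so $\dim_{1/\varphi}(H\cap J)\le g(L)$. It follows that $g(L/\varphi)\le g(L)+g(1/\varphi)$. Taking $L=\varphi h$ gives $g(1/\varphi)\ge\gamma$. Taking $L=1/\varphi$ gives $g(1/\varphi^2)\le4\gamma$.
\end{proof}

\subsection{Filling the interval}

Put $\xi=1/(h\varphi^2)$. It is infinitesimal because $g(1/\varphi^2)<g(h)$. Following~\cite{GKZ}, consider the set of ratios
\[R=\Bigl\{\frac{x_2-x_1}{x_3-x_4}:x_1,\ldots,x_4\in X,\ |x_3-x_4|\ge\varphi\Bigr\},\]
which contains $0$.

\begin{proposition}\label{prop:ratio}
Let $z\in R\cap[-1,2]$ and $y\in\{z,\,z/2,\,(1+z)/2\}$. Then $y$ is within $4\xi$ of $R$, and $\delta(\fl{y/\xi})\le u$.
\end{proposition}
\begin{proof}
Write $y=\alpha/\beta$ with multipliers $\alpha,\beta$ such that $\varphi\le|\beta|\le4$ and $|\alpha|\le2|\beta|$. Put $\Pi=(\alpha,\beta)$ and $L=4/|\beta|\in[1,h]$. We have $\beta H+\alpha H\sqsubset H$, and few intervals of length $h/L$ cover this set. Hence $\dim_1(\beta H+\alpha H)\le g(h/L)\le u-g(L)$. Dividing by $\beta$ and using $hX\sqsubset H$, we get
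\[\dim_L(hX+yhX)\le u-g(L).\]

Take copies $x_1,x_3$ of $x$ such that $x_1,x_3,\Pi$ are mutually independent, and put $\sigma=\fl{h(x_1+yx_3)/L}$. By the last display and~\eqref{eq:scales},
\[\delta(\sigma\given\Pi)\le u-g(L)\le\delta(\sigma\given\Pi,x_3).\]
So $x_3\perp(\Pi,\sigma)$. Let $(x_2,x_4)$ be a copy of $(x_1,x_3)$ over $(\Pi,\sigma)$, independent of $(x_1,x_3)$ over these parameters. Then $x_4\perp(\Pi,x_3)$. By~\eqref{eq:scales}, $\delta(\fl{x_4/\varphi}\given x_3)\ge g(1/\varphi)>0$, so $|x_3-x_4|\ge\varphi$. The two pairs give the same $\sigma$, and therefore
\[\Bigl|y-\frac{x_2-x_1}{x_3-x_4}\Bigr|\le\frac L{h\varphi}\le4\xi.\]

The integers $d=\fl{h(x_2-x_1)}$ and $d'=\fl{h(x_3-x_4)}$ each have dimension at most $u$. They determine $\fl{y/\xi}$ up to $O(1)$ choices, since $y=d/d'+O(\xi)$. Moreover, $\delta(d'\given\Pi,x_3)=u$. Hence $2u\ge\delta(d,d')\ge\delta(\fl{y/\xi})+u$.
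\end{proof}

\begin{theorem}\label{thm:spread}
Conditions {\rm(C1)--(C3)} imply $\delta(\fl{\rho^ux}\given\Pi_0)=u$.
\end{theorem}
\begin{proof}
Let $\theta$ be the largest distance from a point of $[0,1]$ to $R\cap[-1,2]$. Every point of $[0,1]$ is $z/2$ or $(1+z)/2$ for some $z\in[0,1]$. So Proposition~\ref{prop:ratio} gives $\theta\le\theta/2+4\xi$, that is, $\theta\le8\xi$. The definable set $\{\fl{y/\xi}:y\in R\cap[-1,2]\}$ therefore has $\Omega(1/\xi)$ elements. Each has dimension at most $u$, so the standard part of $\log_\rho(1/\xi)$ is at most $u$. By~\eqref{eq:scales} with $L=1/\varphi^2$,
\[\delta(\fl{\rho^ux})\ge\delta(\fl{x/\xi})\ge u-4\gamma.\]
This remains true when the added parameters are dropped, and $\gamma$ is arbitrary. The reverse inequality holds because $|x|\le1$.
\end{proof}

\section{Bounding the number of swaps}\label{sec:main}

Theorem~\ref{thm:spread} spreads the swaps of one line over an interval that may depend on the line. To contradict Theorem~\ref{thm:active}, we need an interval that serves many lines at once.

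\begin{proposition}\label{prop:class}
There is an $\varepsilon>0$ such that every slope class has $|S|=O(n^{4/3-\varepsilon})$.
\end{proposition}
\begin{proof}
Suppose not, and let $e$ be the typical swap from Section~\ref{sec:extremal}. In this proof all parameters are written out. Fix $\eta<\kappa u/6$, and apply Section~\ref{sec:pieces} again with $v=\eta$. Let $D'$ be the cell of $e$ in this second decomposition.

Divide time into $O(\rho^{\eta/2})$ intervals, each containing the first points of an $O(\rho^{-\eta/2})$ fraction of the pieces of $D'$. By Proposition~\ref{prop:basic}(ii), the piece of $e$ lies over a single interval $I$. We have $\delta(I\given D')=\eta/2$, and so $\delta(I)\le3\eta$. By Proposition~\ref{prop:basic}(i), one of the two lines of $e$, say $\ell_0$, satisfies $\delta(I\given D',\ell_0)\ge\eta/4$.

Use this line in Section~\ref{sec:extremal} to obtain $\Pi_0$, $\psi$, and $x$. By the choice of the directions, and since $\delta(D\given\ell_0)=0$, we have $e\perp\Pi_0$ over $\ell_0$. As $e$ determines $D'$ and $I$, it follows that $\delta(I\given\Pi_0,D')\ge\eta/4$.

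Divide $[-1,1]$ into $\lceil\rho^{\eta/8}\rceil$ equal intervals, and let $Q$ be the one containing $x$. Theorem~\ref{thm:spread} gives $\delta(Q\given\Pi_0)=\eta/8>0$. So $Q$ is at distance at least $|Q|$ from the pole of $\psi^{-1}$, and the derivative of $\psi^{-1}$ varies on $Q$ by a factor of at most $4$. Let $J=\psi^{-1}(Q)$. Since $\delta(I\given\Pi_0,D',Q)\ge\eta/8>0$, the interval $I$ contains neither end of $J$. Both intervals contain the time of $e$, so $I\subseteq J$.

Divide $I$ into $W=\lceil\rho^u\rceil$ windows of equal length, and let $I'$ be the one containing the time of $e$. The image $\psi(I')$ has length $O(1/W)$. By Theorem~\ref{thm:spread}, $\delta(I'\given\ell_0)\ge\delta(I'\given\Pi_0)\ge u$. Since $\delta(\ell_0)=3$,
\[\delta(\ell_0,I'\given I)\ge3+u-3\eta.\]
But $\ell_0$ is active in $I'$. By Theorem~\ref{thm:active}, the active pairs for these $W$ windows form an $I$-definable set of dimension at most $3+u-\kappa u/2$. This contradicts the choice of $\eta$.
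\end{proof}

\begin{theorem}\label{thm:main}
There is an absolute constant $\varepsilon>0$ such that, for every connected graph with $n$ vertices and $m$ edges whose weights are linear functions of one parameter, the minimum spanning tree has $O(mn^{1/3-\varepsilon})$ breakpoints.
\end{theorem}
\begin{proof}
Take $\varepsilon\le1/3$ from Proposition~\ref{prop:class}. Partition the edges into $\lceil m/n\rceil=O(m/n)$ slope classes. Slopes decrease along a chain, so each chain changes class $O(m/n)$ times. This accounts for $O(m)$ swaps. Every other swap lies within one class, and each class has $O(n^{4/3-\varepsilon})$ of them.
\end{proof}

\begin{corollary}
For two vertices of such a graph, the minimum bottleneck weight of a path between them has $O(mn^{1/3-\varepsilon})$ breakpoints.
\end{corollary}
\begin{proof}
This function is the weight of the minimum spanning tree of $G$, minus that of the graph obtained by identifying the two vertices.
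\end{proof}

\section{Discussion}

Theorem~\ref{thm:main} shows that Dey's bound is not tight for graphs, and that graphic matroids have polynomially fewer breakpoints than general matroids. It does not determine the true order of growth. The argument by ultraproducts also gives no value for $\varepsilon$, and we expect that any value extracted from it would be very small.

The two halves of the proof need different assumptions. Sections~\ref{sec:extremal} and~\ref{sec:spread} use only the concave chains, but they rely on the lines being straight. Proposition~\ref{prop:active} relies on the graph, but uses only that two weight functions cross at most once. Does a power saving hold for graphs whose weight functions are pseudolines? Does Proposition~\ref{prop:active}, and with it the power saving, extend to regular or binary matroids?

\end{document}
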